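# Embeddings of orientable $n$-manifolds in $(2n-2)$-space for even $n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N$ be a closed orientable smooth manifold of even dimension $n\ge6$. We prove that *$N$ embeds smoothly in $\mathbb R^{2n-2}$ if and only if its normal Stiefel–Whitney class $\overline w_{n-2}(N)$ is zero.* This condition always holds when $n$ is not a power of 2. In particular, *every closed orientable 6-manifold embeds in $\mathbb R^{10}$*, and the number 10 cannot be lowered. The case $n=6$ lies outside Haefliger's metastable range. The proof constructs the complement of the embedding by Kreck's modified surgery.

## 1. Introduction and main results

This paper determines *which closed orientable manifolds of even dimension $n\ge6$ embed in $\mathbb R^{2n-2}$*. Manifolds and embeddings are smooth, and (co)homology has integer coefficients unless others are shown. We write $\overline w_i(N)\in H^i(N;\mathbb Z_2)$ for the Stiefel–Whitney classes of the stable normal bundle.

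**Embedding Theorem 1.1.** *A closed orientable manifold $N$ of even dimension $n\ge6$ embeds in $\mathbb R^{2n-2}$ if and only if $\overline w_{n-2}(N)=0$.*

**Corollary 1.2.** (a) *If $n\ge6$ is even and not a power of 2, then every closed orientable $n$-manifold embeds in $\mathbb R^{2n-2}$.*

(b) *If $n=2^i+2$ with $i\ge2$, then $2n-2$ is the least dimension of a Euclidean space containing every closed orientable $n$-manifold. For $n=6$ this dimension is 10.*

The 'only if' part of the theorem is classical: the normal bundle of an embedding has zero Euler class. The 'if' part was known under additional hypotheses.

- Haefliger and Hirsch proved it for simply connected $N$ and $n\ge8$ [HH63]. We use their result.
- Thomas took up the problem for general orientable manifolds and obtained sufficient conditions [Th76]. His tool is Haefliger's embedding theory, which requires $n\ge7$ here.
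- For $n=6$, Wall proved it for simply connected spin manifolds with torsion-free homology [Wa66]; see also [Sk08, Theorem 2.11].

The new point is that *no hypothesis on the fundamental group, on torsion or on the other characteristic classes is needed, and that $n=6$ is included*. To the best of our knowledge, the case $n=6$ was open even for simply connected manifolds.

*Proof of Corollary 1.2.* (a) We need $\overline w_{n-2}(N)=0$. This is known [MP63], and we recall the argument.

For $a\in H^2(N;\mathbb Z_2)$ we have $\overline w_{n-2}\,a=\chi(Sq^{n-2})a$, where $\chi$ is the conjugation of the Steenrod algebra. Identities between Steenrod operations on 2-dimensional classes can be tested on $x_1x_2\in H^2(\mathbb RP^\infty\times\mathbb RP^\infty;\mathbb Z_2)$, and
$$\chi(Sq)(x_1x_2)=\sum_{i,j}x_1^{2^i}x_2^{2^j}.$$
So $\chi(Sq^{n-2})a=0$ unless $n=2^i+2^j$, where $i>j\ge1$ by hypothesis. In that case $\chi(Sq^{n-2})a=b^{2^j}$ for a class $b$ of odd degree $t=2^{i-j}+1$. Then $b^{2^j}=Sq^1(b^{2^j-2}Sq^{t-1}b)=0$, since $N$ is orientable.

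(b) Put $l=2^{i-1}$. The Dold manifold $P(1,l)$ has dimension $2l+1$ and total Stiefel–Whitney class $(1+c)(1+c+d)^{l+1}$, where $c^2=d^{l+1}=0$ [Do56]. So it is orientable, and $\overline w_{2l-1}=cd^{l-1}\ne0$. Hence $P(1,l)\times S^1$ does not embed in $\mathbb R^{2n-3}$. $\square$

### The general Embedding Problem

This subsection is background only. The Embedding Problem asks for the least $m$ such that a given manifold, or every manifold of a given class, embeds in $\mathbb R^m$; see the survey [Sk08].

Every closed orientable $n$-manifold with $n\ge2$ embeds in $\mathbb R^{2n-1}$. For $n=2,3,4,5$ this is optimal, so $n=6$ is the first dimension in which one can hope for $\mathbb R^{2n-2}$. Haefliger's theory applies in the metastable range $2m\ge3n+3$, and the pair $(n,m)=(6,10)$ misses that range.

The Embedding Conjecture predicts that every closed $n$-manifold embeds in $\mathbb R^{2n+1-\alpha(n)}$, where $\alpha(n)$ is the number of ones in the binary expansion of $n$. For orientable manifolds of even dimension, Corollary 1.2(a) confirms this when $\alpha(n)=3$ and improves it by one when $\alpha(n)=2$.

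## 2. An overview of the proof

We explain the strategy, state the preparatory results, and define the one secondary invariant that we need. Then we deduce Theorem 1.1 from results proved in §3 and §4.

Components can be embedded separately, so we keep the following convention:

- *$N$ is a closed connected oriented manifold of even dimension $n\ge6$. We put $r:=n-3$, which is odd, and $A:=H_1(N)$.*

### A general strategy for the existence problem

Crowley and Skopenkov [CS08] classify embeddings of 4-manifolds in $\mathbb R^7$ by applying modified surgery [Kr99] to complements. Their key idea is that one needs the homotopy type of the complement only below the middle dimension. What remains is a bordism problem, and its obstructions are studied by varying all the choices involved.

We use this idea to *construct* a complement. Suppose that $N\subset S^{2n-2}$. By Alexander duality, the only reduced homology groups of the complement below the middle dimension $r+2$ are $H_r\cong\mathbb Z$ and $H_{r+1}\cong A$. This suggests the model
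$$K(\mathbb Z,r)\times K(A,r+1),$$
however complicated $\pi_1(N)$ is. We choose a candidate for the normal bundle and a map from its sphere bundle to the model. We vary both until this map is null-bordant. Surgery then turns a null-bordism into a complement.

Constructing embeddings by surgery goes back to Levine and Browder, see [Br68]; cf. [Fa94] for 4-manifolds. The splittings of the cohomology of the sphere bundle that we vary appear in Massey's non-embedding arguments [Ma59].

### Preparatory results

'Framed' means stably framed, and 'null-bordant' refers to framed bordism. We identify a cohomology class with a map to an Eilenberg–MacLane space. Reduction modulo 2 is denoted by $\rho$, and is omitted in products with classes modulo 2.

A *formal normal bundle* of an oriented manifold $Q$ is an oriented vector bundle $\nu$ of rank $r+1$ together with a stable trivialization of $TQ\oplus\nu$. Equivalently, it is a lift of the stable normal bundle to $BSO(r+1)$. It gives framings of the disk bundle $D(\nu)$ and of the sphere bundle $S(\nu)$.

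For $Q=N$ we denote the sphere bundle by $\pi:Y\to N$; it has dimension $2r+3$. Let
$$\pi^!:H_j(N)\to H_{j+r}(Y)\quad\text{and}\quad\pi_!:H^{j+r}(Y)\to H^j(N)$$
be the Gysin maps, with any coefficients. We omit $\pi^*$ from the notation.

**Complement Theorem 2.1.** *Let $\nu$ be a formal normal bundle of $N$, let $B$ be an $(r-1)$-connected CW-complex of finite type, and let $f:Y\to B$ be a null-bordant map. Assume that*

- *$f_*\pi^!:H_j(N)\to H_{j+r}(B)$ is an isomorphism for $j=0,1$;*
- *its cokernel $\Gamma$ for $j=2$ has order at most 2, and $\Gamma=0$ if $n=6$.*

*Then $N$ embeds in $\mathbb R^{2n-2}$.*

A *fibre class* is a class $z\in H^r(S(\nu))$ with $\pi_!z=1$. It exists if and only if the Euler class $e(\nu)$ is zero. Two fibre classes differ by a class from the base. The coboundary of $z$ is the Thom class, so
$$\pi_!Sq^2z=w_2(\nu)=w_2(N).\tag{1}$$
We call $(\nu,z)$ a *normal pair*. A normal pair of $N$ is *bounding* if $z:Y\to K(\mathbb Z,r)$ is null-bordant.

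**Normal Bundle Lemma 2.2.** *If $\overline w_{n-2}(N)=0$, then $N$ has a bounding normal pair.*

### The definition of the invariant $\varkappa$

For a closed framed $i$-manifold $V$ and a map $v:V\to Q$, let $[V,v]\in\pi_i^s(Q)$ be the reduced bordism class. Let
$$\sigma:\pi_i^s(K(G,j))\to\pi_{i+1}^s(K(G,j+1))$$
be induced by the canonical map $\Sigma K(G,j)\to K(G,j+1)$. For a closed framed $(2r+3)$-manifold $V$ and $v\in H^{r+1}(V;\mathbb Z_2)$ define
$$\varkappa(v):=\sigma[V,v]\in\pi^s_{2r+4}(K(\mathbb Z_2,r+2))\cong\mathbb Z_2.$$
The isomorphism is recalled in Lemma 3.2. Thus $\varkappa(v)$ is the value of the Kervaire form, in the sense of Brown [Br72], on the suspension of $v$.

**Detection Lemma 2.3.** *Let $V$ be a closed framed $(2r+3)$-manifold.*

(a) *The map $\varkappa:H^{r+1}(V;\mathbb Z_2)\to\mathbb Z_2$ is additive.*

(b) *Let $G$ be cyclic and $v\in H^{r+1}(V;G)$. If $G$ has odd order, then $[V,v]=0$. Otherwise $[V,v]=0$ provided that $\varkappa(\rho v)=0$.*

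(c) *There is $\varepsilon_r\in\mathbb Z_2$, depending only on $r$ and with $\varepsilon_3=1$, such that*
$$\langle x\,z\,Sq^2z,[V]\rangle=\varepsilon_r\,\varkappa(zx)\quad\text{for all }z\in H^r(V),\ x\in H^1(V;\mathbb Z_2).$$

### The outline of the proof

A normal pair $(\nu,z)$ of $N$ is *untwisted* if $\varkappa(zx)=0$ for all $x\in H^1(N;\mathbb Z_2)$. Let $\iota\in H^1(N;A)$ correspond to the identity of $A$.

**Untwisting Lemma 2.4.** *If $N$ has a bounding normal pair, then it has an untwisted bounding normal pair.*

**Null-bordism Lemma 2.5.** *For each untwisted bounding normal pair there is $\beta\in H^{r+1}(N;A)$ such that the map*
$$f=(z,\ z\iota+\beta):Y\to K(\mathbb Z,r)\times K(A,r+1)$$
*is null-bordant.*

One case needs a finer model of the complement.

**Lemma 2.6.** *If $n=6$ and $w_2(N)$ vanishes on $H_2(N)$, then there are $\nu$, $B$ and $f$ satisfying the hypotheses of the Complement Theorem 2.1.*

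*Proof of the 'if' part of the Embedding Theorem 1.1.* Take $\nu$ and $f$ given by Lemmas 2.2, 2.4 and 2.5. For $B=K(\mathbb Z,r)\times K(A,r+1)$ we have
$$H_r(B)=\mathbb Z,\qquad H_{r+1}(B)=A,\qquad H_{r+2}(B)=\mathbb Z_2.$$
The last group is detected by $Sq^2$ of the fundamental class of $K(\mathbb Z,r)$.

Since $\pi_!z=1$ and $\pi_!(z\iota+\beta)=\pm\iota$, the map $f_*\pi^!$ is an isomorphism for $j=0,1$. By (1), for $j=2$ it is the evaluation of $w_2(N)$.

So the Complement Theorem 2.1 applies unless $n=6$ and $w_2(N)$ vanishes on $H_2(N)$. That case is covered by Lemma 2.6. $\square$

## 3. Further details for the proof

### Proof of the Detection Lemma 2.3

The first lemma is standard, cf. [BM58].

**Lemma 3.1.** *Let $j\ge3$, $K=K(G,j)$ and $K'=K(G,j+1)$.*

(a) *We have $\pi_i^s(K)=0$ for $j<i<2j$. If $Q$ is $(c-1)$-connected and $i<2j+c$, then*
$$\pi_i^s(Q\wedge K)\cong\widetilde H_{i-j}(Q;G),\qquad[V,(g,v)]\mapsto\pm g_*(v\cap[V]).$$

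(b) *For $i<3j$ there is an exact sequence*
$$\pi^s_{i+2}(K')\xrightarrow{\Delta}\pi_i^s(K\wedge K)\xrightarrow{\mu}\pi_i^s(K)\xrightarrow{\sigma}\pi^s_{i+1}(K')\xrightarrow{\Delta}\pi^s_{i-1}(K\wedge K).$$
*Up to sign, $\mu[V,(v,v')]=[V,v+v']-[V,v]-[V,v']$. Up to sign, $\Delta$ is induced by the diagonal of $K'$ and the isomorphism $\pi^s_{i+2}(K'\wedge K')\cong\pi^s_i(K\wedge K)$.*

*Proof.* (a) The first assertion is the Freudenthal theorem. It shows that the fibre of the map of spectra $\Sigma^\infty K\to\Sigma^jHG$ is $(2j-1)$-connected. Smashing with $Q$ gives the second assertion.

(b) Filter $K'=BK$ by the bar construction. The first stage is $\Sigma K$. The second stage is the cone of the Hopf construction $\Sigma K\wedge K\to\Sigma K$, and its reduced diagonal factors through the quotient map onto $\Sigma K\wedge\Sigma K$. All further cells have dimension at least $3j+3$. Take the exact stable homotopy sequence of the pair $(K',\Sigma K)$. $\square$

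For cyclic $G$ put
$$\theta:=[S^j\times S^j,v_1+v_2]\in\pi^s_{2j}(K(G,j)).$$
Here the spheres have their bounding framings, and $v_1,v_2$ are the pull-backs of a generator of $H^j(S^j;G)$.

**Lemma 3.2.** *Let $G$ be cyclic and $j\ge3$.*

(a) *The group $\pi^s_{2j}(K(G,j))$ is generated by $\theta$. If $j$ is odd, then $2\theta=0$. If $G=\mathbb Z_2$, then the group has order 2.*

(b) *If $j$ is even, then $\sigma$ is injective on $\pi^s_{2j+1}(K(G,j))$.*

(c) *If $j$ is odd, then $\pi^s_{2j+1}(K(\mathbb Z,j))=0$.*

*Proof.* (a) By Lemma 3.1 the group is the cokernel of
$$\Delta:\pi^s_{2j+2}(K')\to G\otimes G,\qquad[V,v]\mapsto\pm\langle v^2,[V]\rangle,$$
and $\mu$ takes a generator of $G\otimes G$ to $\pm\theta$. For odd $j$, the value of $\Delta$ on $[S^{j+1}\times S^{j+1},v_1+v_2]$ is twice a generator. For $G=\mathbb Z_2$ we have $\Delta=0$, because the Wu classes of a framed manifold vanish.

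(b) We show that $\Delta$ maps onto $\pi^s_{2j+1}(K\wedge K)\cong\operatorname{Tor}(G,G)$. We may assume that $G=\mathbb Z_p$ for some integer $p\ge2$. Identify $\operatorname{Tor}(G,G)$ with $\mathbb Z_p$. Then $\Delta[V,v]=\pm\langle v\,\delta v,[V]\rangle$, where $\delta$ is the Bockstein of $\mathbb Z_p\to\mathbb Z_{p^2}\to\mathbb Z_p$.

Since $j+2$ is even, there is a stably trivial bundle of rank $j+2$ over $S^{j+2}$ with Euler number $\operatorname{lcm}(2,p)$. Let $V$ be its sphere bundle. Then $\delta:H^{j+1}(V;\mathbb Z_p)\to H^{j+2}(V;\mathbb Z_p)$ is an isomorphism of cyclic groups of order $p$. By Poincaré duality, $\Delta[V,v]$ is a generator when $v$ is.

(c) Here $\pi^s_{2j+1}(K\wedge K)\cong H_{j+1}(K)=0$. So our group embeds in the kernel of $\Delta:\pi^s_{2j+2}(K')\to\mathbb Z$. By (a) the domain of this map is generated by $\theta$, and $\Delta\theta=\pm2$. Hence the kernel is zero. $\square$

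Let $\omega$ be the orthogonal complement in $TS^{r+2}$ of the vector field $p\mapsto\sqrt{-1}\,p$. Then $D(\omega)\times I$ is a tubular neighbourhood of the diagonal in $S^{r+2}\times S^{r+2}$. The standard framing of this product makes $\omega$ a formal normal bundle of $S^{r+2}$. Let $z_\omega\in H^r(S(\omega))$ be its fibre class.

**Lemma 3.3.** *We have $\rho\sigma^2[S(\omega),z_\omega]\ne0$.*

*Proof.* The framing gives an element $t\in\pi^s_{2r+3}(D(\omega)/S(\omega))$. Since the coboundary of $z_\omega$ is the Thom class, $\sigma[S(\omega),z_\omega]$ is, up to sign, the image of $t$ under the Thom class.

The suspension of $D(\omega)/S(\omega)$ is the Thom space of $TS^{r+2}$. The suspension of $t$ is represented by the collapse of $S^{r+2}\times S^{r+2}$ onto this Thom space. The collapse pulls the Thom class back to $\pm v_1\pm v_2$. So the element in question is $\theta\ne0$. $\square$

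*Proof of the Detection Lemma 2.3.* Part (a) holds because $\sigma\mu=0$.

For (b), by Lemma 3.2(b) it suffices to show that $\sigma[V,v]=0$. By Lemma 3.2(a) this element is $0$ or $\theta$. If $|G|$ is odd, then $\theta=0$. Otherwise $\rho\theta\ne0$. This proves (b).

For (c) put $K=K(\mathbb Z,r)$ and
$$\varepsilon_r:=\langle z_\omega Sq^2z_\omega,[S(\omega)]\rangle.$$
For $r=3$ we have $S(\omega)=SU(3)$, so $\varepsilon_3=1$.

Both sides of the required equality define homomorphisms on $\pi^s_{2r+3}(K\wedge\mathbb RP^\infty)$. Consider the Atiyah–Hirzebruch spectral sequence with terms $\widetilde H_p(\mathbb RP^\infty;\pi_q^s(K))$, $p+q=2r+3$. The term with $q=r$ vanishes because $r+3$ is even. By Lemmas 3.1(a) and 3.2(c), only $q=2r$ and $q=2r+2$ remain. So the group is generated by elements of the following two kinds.

*The product $\mathbb RP^3\times S^r\times S^r$, with $z=v_1+v_2$ and with $x$ from $\mathbb RP^3$.* Here $Sq^2z=0$. Also $\varkappa(zx)=\varkappa(v_1x)+\varkappa(v_2x)=0$, because each of the classes $v_1x$, $v_2x$ extends over the null-bordism obtained by filling in the other sphere.

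*The products $S^1\times U$, with $[U,z]\in\pi^s_{2r+2}(K)$ and with $x$ from the bounding circle $S^1$.* Here
$$\varkappa(zx)=\rho\sigma^2[U,z],\tag{2}$$
and the left side of (c) is $\langle zSq^2z,[U]\rangle$. By Lemma 3.3 and the definition of $\varepsilon_r$, it suffices to show that this number vanishes on $\ker\rho\sigma^2$.

By Lemma 3.2(a,b), $\ker\rho\sigma^2=\ker\sigma=\operatorname{im}\mu$. On $\mu[U,(v,v')]$ the number equals
$$\langle vSq^2v'+v'Sq^2v,[U]\rangle=\langle Sq^2(vv'),[U]\rangle=0,$$
since $v,v'$ are integral and $U$ is framed. $\square$

### Proof of the Normal Bundle Lemma 2.2

**Lemma 3.4.** *Let $W$ be a compact connected oriented 7-manifold with boundary $N$, such that $H_1(N)\to H_1(W)$ is onto. Then the stable normal bundle of $W$ lifts to $BSO(3)$.*

*Proof.* The obstructions lie in $H^j(W;\pi_{j-1}(SO/SO(3)))$ for $4\le j\le7$.

The first one is $\overline w_4(W)$. The Wu classes of $W$ vanish in odd degrees and in degrees above 3. So $w_4=w_2^2$, and $\overline w_4=w_4+w_2^2=0$.

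Next, $\pi_4(SO/SO(3))=0$, because $\pi_4(SO)=0$ and $\pi_3(SO(3))\to\pi_3(SO)$ is injective. Finally, the groups for $j=6,7$ vanish by duality, since $H_1(W,N)=H_0(W,N)=0$. $\square$

*Proof of Lemma 2.2 for $n=6$.* Since $\Omega_6^{SO}=0$, the manifold $N$ bounds an oriented manifold $W$. By surgery we may take $W$ simply connected. Let $\xi$ be the rank 3 bundle given by Lemma 3.4. Then $\xi\oplus\mathbb R$ is a formal normal bundle of $W$ with zero Euler class. Choose a fibre class and restrict to $N$. The manifold $S(\xi\oplus\mathbb R)$ is the required null-bordism. $\square$

*Proof of Lemma 2.2 for $n\ge8$.* Surgery on circles gives an oriented bordism $W$ from $N$ to a simply connected manifold $N'$. It is obtained from $N\times I$ by adding 2-handles, and from $N'\times I$ by adding $(n-1)$-handles. The restriction $H^{n-2}(W;\mathbb Z_2)\to H^{n-2}(N;\mathbb Z_2)$ is injective. Hence $\overline w_{n-2}$ vanishes for $W$, and so for $N'$.

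By the theorem of Haefliger and Hirsch quoted in §1, $N'$ embeds in $S^{2n-2}$. Let $\nu'$ be the normal bundle. By Alexander duality, a generator of $H^r$ of the complement restricts to a fibre class $z'$. The complement is a null-bordism of $(S(\nu'),z')$.

The obstruction to extending the formal normal bundle $\nu'$ over an $(n-1)$-handle lies in $\pi_{n-2}(SO/SO(n-2))\cong\mathbb Z$. A generator of this group corresponds to $TS^{n-2}$, which has Euler number 2. So twice the obstruction is, up to sign, the value of $e(\nu')=0$ on the attaching sphere. Thus $\nu'$ extends to a formal normal bundle $\nu_W$ of $W$.

The restriction $H^j(W)\to H^j(N')$ is injective for $j=r+1$ and bijective for $j=r$. Hence $e(\nu_W)=0$, and $z'$ extends to a fibre class of $\nu_W$. The restriction to $N$ is a bounding normal pair. $\square$

### Proof of the Untwisting Lemma 2.4

Let $(\nu,z)$ be a bounding normal pair. By Lemma 2.3(a) the function $x\mapsto\varkappa(zx)$ is linear. So there is an embedded circle $\gamma\subset N$ such that $\varkappa(zx)=\langle x,[\gamma]\rangle$ for all $x\in H^1(N;\mathbb Z_2)$.

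Give $N_1:=S^1\times S^{r+2}$ the product of the bounding framing of $S^1$ with the normal pair $(\omega,z_\omega)$. This normal pair is bounding. By (2) and Lemma 3.3, we have $\varkappa(z_\omega x_1)=1$ for the non-zero class $x_1\in H^1(N_1;\mathbb Z_2)$.

Attach $S^1\times D^{r+2}\times I$ to $(N\sqcup N_1)\times I$ along neighbourhoods of $\gamma$ and of $S^1\times\mathrm{pt}$. We obtain an oriented bordism $W$ from $N\sqcup N_1$ to a copy of $N$. Up to homotopy, $W$ is $N\sqcup N_1$ with a 1-cell and a 2-cell attached. Since $r\ge3$, the two normal pairs extend to a normal pair of $W$. Let $(\nu',z')$ be its restriction to the new copy of $N$. It is bounding.

Each $x\in H^1(N;\mathbb Z_2)$ extends over $W$ so that its restriction to $N_1$ is $\langle x,[\gamma]\rangle x_1$. Its restriction to the new copy of $N$ is then $x$. By bordism invariance,
$$\varkappa(z'x)=\varkappa(zx)+\langle x,[\gamma]\rangle=0.\qquad\square$$

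### Proof of the Null-bordism Lemma 2.5

Write $A=A_1\oplus\dots\oplus A_s$, where each $A_i$ is cyclic of infinite or prime power order. Let $x_i\in H^1(N;A_i)$ be the components of $\iota$.

Suppose that $w_2(N)$ vanishes on $H_2(N)$. Then we choose the decomposition so that
$$w_2(N)=x_1^*e\quad\text{for some }e\in H^2(K(A_1,1);\mathbb Z_2).\tag{3}$$
Here $A_1=0$ if $w_2(N)=0$. Otherwise $A_1$ is a cyclic 2-group and $e\ne0$.

To arrange (3), regard $w_2(N)\in\operatorname{Ext}(A,\mathbb Z_2)$ as a linear function on the elements of order at most 2 in $A$. Among the summands on which this function is non-zero, let $A_1$ have the largest order. For every other such summand, replace its generator $a_i$ by $a_i+(|A_1|/|A_i|)a_1$. The function is then non-zero only on $A_1$.

Given $\beta_i\in H^{r+1}(N;A_i)$, put
$$u_i:=zx_i+\beta_i\in H^{r+1}(Y;A_i),\qquad b_i:=\beta_i\cap[N]\in H_2(N;A_i).$$
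Let $t_{ij}\in\operatorname{Tor}(A_j,A_i)$, $1\le j\le s$, be the components of the image of $b_i$ under the universal coefficient map $H_2(N;A_i)\to\operatorname{Tor}(A,A_i)$. By Poincaré duality $b_i$ can be chosen arbitrarily. Hence so can all the $t_{ij}$.

The next lemma is also used in the proof of Lemma 2.6.

**Lemma 3.5.** *Let $(\nu,z)$ be an untwisted normal pair, and let $g:Y\to B_0$ be a null-bordant map to an $(r-1)$-connected complex. Let $J\subset\{1,\dots,s\}$.*

(a) *The map $(g,(u_i)_{i\in J}):Y\to B_0\times\prod_{i\in J}K(A_i,r+1)$ is null-bordant if the following elements vanish for all $i,j\in J$ with $i<j$:*
$$\lambda_i:=g_*(u_i\cap[Y])\in H_{r+2}(B_0;A_i),$$
$$\lambda_{ij}:=(u_j)_*(u_i\cap[Y])\in H_{r+2}(K(A_j,r+1);A_i)\cong\operatorname{Tor}(A_j,A_i).$$

(b) *We have $\lambda_i=\pm g_*\pi^!b_i+c_i$ and $\lambda_{ij}=\pm t_{ij}+c_{ij}$. Here $c_i$ depends on none of the $\beta$'s, and $c_{ij}$ depends only on $\beta_j$.*

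*Proof.* (a) Stably, the product splits as the wedge of the smash products of its factors. Smash products of three or more factors are $(3r+1)$-connected, so they do not contribute in dimension $2r+3$. The component in the unreduced bordism group of $B_0$ is zero by hypothesis. By Lemma 3.1(a), the components for two factors are the $\lambda_i$ and the $\lambda_{ij}$.

The remaining components are $[Y,u_i]$. They vanish by Lemma 2.3(b), because
$$\varkappa(\rho u_i)=\varkappa(z\,\rho x_i)+\varkappa(\rho\beta_i)=0$$
whenever $A_i$ has even or infinite order. The first summand is zero since the pair is untwisted. The second is zero since $\beta_i$ extends over $D(\nu)$.

(b) We have $u_i\cap[Y]=zx_i\cap[Y]\pm\pi^!b_i$, which gives the first formula. The map $(u_j)_*\pi^!$ is induced by a chain map, so it respects the universal coefficient sequences. On $H_1(N)$ it is $\pm x_j$, whatever $\beta_j$ is. Hence it takes $b_i$ to $\pm t_{ij}$. $\square$

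*Proof of Lemma 2.5.* Apply Lemma 3.5 with $B_0=K(\mathbb Z,r)$, $g=z$ and $J=\{1,\dots,s\}$. Choose $\beta_s,\beta_{s-1},\dots,\beta_1$ in this order so that
$$\lambda_{ij}=0\ \text{ for }j>i,\qquad t_{ij}=0\ \text{ for }j\le i.$$

It remains to deal with $\lambda_i\in H_{r+2}(K(\mathbb Z,r);A_i)\cong A_i/2A_i$. If this group is non-zero, then by Lemma 2.3(c) and (1),
$$\lambda_i=\langle u_iSq^2z,[Y]\rangle=\varepsilon_r\varkappa(z\,\rho x_i)+\langle w_2(N),\rho b_i\rangle=\langle w_2(N),\rho b_i\rangle.$$

Suppose that $w_2(N)$ is non-zero on $H_2(N)$. Then at each step we can make $\lambda_i=0$ by adding to $b_i$ an element of $H_2(N)\otimes A_i$. This changes no $t_{ij}$.

Otherwise (3) holds, and $\lambda_i=\langle e,\rho(x_1)_*b_i\rangle$. Since $H_2(K(A_1,1))=0$, the class $(x_1)_*b_i$ is determined by $t_{i1}$. But $t_{i1}=0$, so $\lambda_i=0$. $\square$

### Proof of Lemma 2.6

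Here $r=3$, and we use the decomposition satisfying (3).

*Step 1. A null-bordism of $N$.* We claim that $N$ bounds an oriented manifold $W$ over which $x_1$ extends, with $w_2(W)=x_1^*e$.

For $A_1=0$ this holds because $\Omega_6^{Spin}=0$. Let $A_1\ne0$. We show that the 6-dimensional spin bordism group of $K(A_1,1)$, twisted by $e$, is zero.

In the spectral sequence with $E^2_{p,q}=H_p(K(A_1,1);\Omega_q^{Spin})$, the only non-zero terms of total degree 6 are $E^2_{5,1}$ and $E^2_{4,2}$, both of order 2. The differential $E^2_{6,1}\to E^2_{4,2}$ is dual to $Sq^2+e$. The differential $E^2_{7,0}\to E^2_{5,1}$ is reduction modulo 2, which is onto here, followed by the dual of $Sq^2+e$ [Te93]. If $a$ generates $H^1(K(A_1,1);\mathbb Z_2)$, then
$$(Sq^2+e)e^2=e^3\ne0,\qquad(Sq^2+e)(ae^2)=ae^3\ne0.$$
So both differentials are onto, and the claim follows.

By surgery we may assume that $W$ is connected and that $x_1$ induces an isomorphism $\pi_1(W)\cong A_1$. Then Lemma 3.4 gives a rank 3 bundle $\xi$ over $W$ with $w_2(\xi)=x_1^*e$. Put $\nu:=(\xi\oplus\mathbb R)|_N$.

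*Step 2. The space $B_0$.* Let $L$ be the homotopy pull-back of
$$BSO(3)\xrightarrow{w_2}K(\mathbb Z_2,2)\xleftarrow{e}K(A_1,1).$$
The fibre of $L\to K(A_1,1)$ is the 3-connected space $BSpin(3)$. So $H_1(L)=A_1$ and $H_2(L)=0$.

Let $T$ be the Thom space of the canonical rank 3 bundle over $L$. Let $B_0$ be obtained from $T$ by killing $\pi_i$ for $i\ge5$. Then $B_0$ is 2-connected and of finite type, and
$$H_3(B_0)=\mathbb Z,\qquad H_4(B_0)=A_1,\qquad H_5(B_0)=0.$$

The pair $(\xi,x_1)$ gives a map $W\to L$. Collapsing the section at infinity gives a map $S(\xi\oplus\mathbb R)\to T\to B_0$. Its restriction $g:Y\to B_0$ is null-bordant by construction. On $H_1(N)$ the map $g_*\pi^!$ is $\pm x_1$.

Let $z$ be the pull-back to $Y$ of the Thom class of $T$. It is a fibre class. Modulo 2 we have $Sq^2z=w_2(\xi)z$ and $z^2=w_3(\xi)z$. Moreover $w_3(\xi)=x_1^*Sq^1e=0$. Hence $zSq^2z=0$. Since $\varepsilon_3=1$, Lemma 2.3(c) shows that $(\nu,z)$ is untwisted.

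*Step 3. The remaining summands of $A$.* Apply Lemma 3.5 with $J=\{2,\dots,s\}$. We have $H_5(B_0;A_i)\cong\operatorname{Tor}(A_1,A_i)$. As in the proof of Lemma 3.5(b), $g_*\pi^!b_i=\pm t_{i1}$.

Choose $\beta_s,\dots,\beta_2$ in this order, using $t_{i1}$ to make $\lambda_i=0$ and $t_{ij}$ to make $\lambda_{ij}=0$ for $j>i$. We obtain a null-bordant map
$$f:Y\to B:=B_0\times\prod_{i\ge2}K(A_i,4).$$
The map $f_*\pi^!$ is an isomorphism for $j=0,1$. Finally $H_5(B)=0$, so $\Gamma=0$. $\square$

## 4. Proof of the Complement Theorem 2.1

Put $h:=r+2=n-1$. Thus $h$ is odd and $2n-2=2h$.

### Surgery below the middle dimension

Take a compact framed $2h$-manifold $C$ with boundary $Y$, and an extension $F:C\to B$ of $f$. By surgery in the interior of $C$ we may assume that $F$ is $h$-connected [Kr99, Proposition 4]. Define
$$X:=D(\nu)\cup_YC.$$
This is a closed framed $2h$-manifold containing $N$.

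**Lemma 4.1.** (a) *The manifold $X$ is $(h-1)$-connected, and the restriction $H^h(X)\to H^h(N)$ is zero.*

(b) *There is an epimorphism $\varphi:H_h(X)\to\Gamma$ such that each element of $\ker\varphi$ is represented by an embedded sphere in $\operatorname{Int}C$.*

*Proof.* The manifold $C$ is simply connected, and $\pi_1(Y)\to\pi_1(N)$ is onto. So $X$ is simply connected. By the Thom isomorphism, the exact sequence of the pair $(X,C)$ takes the form
$$\dots\to H_{j-r}(N)\xrightarrow{\partial}H_j(C)\to H_j(X)\to H_{j-r-1}(N)\xrightarrow{\partial}H_{j-1}(C)\to\dots,$$
where $F_*\partial=\pm f_*\pi^!$.

For $0<j<h$ the map $F_*:H_j(C)\to H_j(B)$ is an isomorphism. By the hypotheses on $f$ and $B$, so is $\partial:H_{j-r}(N)\to H_j(C)$. Hence $H_j(X)=0$ for $0<j<h$, and the map $H_h(X)\to H_1(N)$ is zero. The latter map is Poincaré dual to the restriction in (a). This proves (a).

It also follows that $H_h(X)=H_h(C)/\partial H_2(N)$. So the epimorphism $F_*:H_h(C)\to H_h(B)$ induces an epimorphism $\varphi:H_h(X)\to\Gamma$.

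An element of $\ker\varphi$ lifts to an element of $\ker F_*$. Such an element comes from $H_{h+1}(B,C)\cong\pi_{h+1}(B,C)$, and so is spherical in $C$. Since $C$ is simply connected and $h\ge3$, Whitney's theorem gives an embedded sphere. $\square$

### Completion of the proof for $n=6$

Here $\Gamma=0$, and $X$ is a closed smooth 4-connected 10-manifold. Its Kervaire invariant is zero [Ke60]. So $H_5(X)$ has a symplectic basis $a_1,\dots,a_k,a_1',\dots,a_k'$ such that embedded spheres representing the $a_i$ have trivial normal bundles.

By Lemma 4.1(b) and the Whitney trick in $C$, the $a_i$ are represented by disjoint spheres in $\operatorname{Int}C$. Surgery on these spheres turns $X$ into a homotopy sphere [KM63, Lemma 7.1], and it does not touch $N$. The complement of a point in a homotopy 10-sphere is diffeomorphic to $\mathbb R^{10}$. $\square$

### Completion of the proof for $n\ge8$

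We use two classical results.

**Haefliger's Theorem** [Ha61]. *If $2m\ge3(n+1)$, then each $(2n-m+1)$-connected map from a closed $n$-manifold to an $m$-manifold is homotopic to an embedding.*

**Zeeman's Engulfing Theorem** [Ze63, Chapter 7]. *Let $P$ be a compact $p$-dimensional subpolyhedron of a closed $k$-connected PL $m$-manifold, where $p\le m-3$ and $2p\le m+k-2$. If the inclusion of $P$ is null-homotopic, then $P$ lies in the interior of a PL $m$-ball.*

The second theorem applies to $N\subset X$ with $p=n$, $m=2n-2$ and $k=n-2$. The interior of a PL ball in $X$ is diffeomorphic to $\mathbb R^{2n-2}$ [St62]. So it suffices to find a null-homotopic embedding $N\to X$.

Since $|\Gamma|\le2$, the free group $H_h(X)$ has a basis $y_1,\dots,y_l$ with $y_2,\dots,y_l\in\ker\varphi$. Represent each $y_i$ by an embedded sphere, taken in $\operatorname{Int}C$ whenever $y_i\in\ker\varphi$. Let
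$$p_i:X\to T_i\simeq S^h\cup e^{2h}$$
be the collapse onto the Thom space of the normal bundle of this sphere.

By Poincaré duality, $(p_1,\dots,p_l):X\to\prod T_i$ is an isomorphism on $H_h$. Both spaces are $(h-1)$-connected and have no homology in degrees strictly between $h$ and $2h$. So this map is $(2h-1)$-connected. Since $n=h+1<2h-1$, a map $N\to X$ is null-homotopic if its compositions with all the $p_i$ are.

If $y_i\in\ker\varphi$, then the corresponding sphere misses $N$, so $p_i|_N$ is null-homotopic. This finishes the proof unless $\varphi(y_1)\ne0$ and $p_1|_N$ is essential. Assume this from now on.

By Lemma 4.1(a), $p_1|_N$ is zero on $H^h$. Hence it factors up to homotopy through the collapse $N\to S^n$ onto the top cell. Since $\pi_n(T_1)\cong\mathbb Z_2$, it is homotopic to the composition
$$N\to S^n\xrightarrow{\eta}S^h\subset T_1,$$
where $\eta$ is the suspended Hopf map.

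Take $a\in H_h(X)$ with $a\cdot y_1=1$ and $a\cdot y_i=0$ for $i\ge2$. Then $\varphi(y)\equiv a\cdot y\pmod2$ for all $y$. Since $h$ is odd, $\varphi(a)=a\cdot a=0$. By Lemma 4.1(b), $a$ is represented by a map $\alpha:S^h\to\operatorname{Int}C$.

The manifold $C$ is $(r-1)$-connected and $r\ge5$. So by Haefliger's Theorem, $\alpha\circ\eta:S^n\to\operatorname{Int}C$ is homotopic to an embedding. Join its image to $N$ by a tube. This gives a new embedding of $N\#S^n\cong N$ in $X$.

The new embedding differs from the old one, up to homotopy, by adding $\alpha\circ\eta$ on the top cell. So its composition with $p_i$ differs from $p_i|_N$ by adding $(a\cdot y_i)\eta$ on the top cell. Since $2\eta=0$, all these compositions are null-homotopic. $\square$

## 5. Remarks

The assumption that $n$ is even cannot be dropped from Theorem 1.1. For $n=2^i+1\ge9$ the manifold $\mathbb RP^n$ is orientable and has $\overline w_{n-2}=0$, but it does not embed in $\mathbb R^{2n-2}$ [Le63, Ma62]. We do not obtain a criterion for odd $n$, nor for non-orientable manifolds.

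If $n$ is a power of 2, then the condition in Theorem 1.1 is a real restriction, because $\overline w_{n-2}(\mathbb CP^{n/2})\ne0$.

For $n\ge8$ the metastable range is used twice: to embed the simply connected manifold $N'$ in §3, and to embed one sphere in §4. For $n=6$ both uses are replaced by the vanishing of 6-dimensional bordism groups, together with Lemma 3.4.

## References

[BM58] W. D. Barcus and J.-P. Meyer, *The suspension of a loop space*, Amer. J. Math. 80 (1958).

[Br68] W. Browder, *Embedding smooth manifolds*, Proc. ICM (Moscow, 1966), Mir, 1968.

[Br72] E. H. Brown, *Generalizations of the Kervaire invariant*, Ann. of Math. 95 (1972).

[CS08] D. Crowley and A. Skopenkov, *A classification of smooth embeddings of 4-manifolds in 7-space, II*, arXiv preprint (2008).

[Do56] A. Dold, *Erzeugende der Thomschen Algebra $\mathfrak N$*, Math. Z. 65 (1956).

[Fa94] F. Fang, *Embedding four manifolds in $\mathbb R^7$*, Topology 33 (1994).

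[Ha61] A. Haefliger, *Plongements différentiables de variétés dans variétés*, Comment. Math. Helv. 36 (1961), 47–82.

[HH63] A. Haefliger and M. W. Hirsch, *On the existence and classification of differentiable embeddings*, Topology 2 (1963).

[Ke60] M. Kervaire, *A manifold which does not admit any differentiable structure*, Comment. Math. Helv. 34 (1960).

[KM63] M. Kervaire and J. Milnor, *Groups of homotopy spheres, I*, Ann. of Math. 77 (1963).

[Kr99] M. Kreck, *Surgery and duality*, Ann. of Math. 149 (1999).

[Le63] J. Levine, *Imbedding and immersion of real projective spaces*, Proc. Amer. Math. Soc. 14 (1963).

[Ma59] W. S. Massey, *On the imbeddability of the real projective spaces in Euclidean space*, Pacific J. Math. 9 (1959), 783–789.

[Ma62] M. Mahowald, *On the embeddability of the real projective spaces*, Proc. Amer. Math. Soc. 13 (1962), 763–764.

[MP63] W. S. Massey and F. P. Peterson, *On the dual Stiefel–Whitney classes of a manifold*, Bol. Soc. Mat. Mexicana 8 (1963).

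[Sk08] A. Skopenkov, *Embedding and knotting of manifolds in Euclidean spaces*, London Math. Soc. Lecture Note Ser. 347 (2008); arXiv:math/0604045.

[St62] J. Stallings, *The piecewise-linear structure of Euclidean space*, Proc. Cambridge Philos. Soc. 58 (1962).

[Te93] P. Teichner, *On the signature of four-manifolds with universal covering spin*, Math. Ann. 295 (1993).

[Th76] E. Thomas, *Embedding manifolds in Euclidean space*, Osaka J. Math. 13 (1976), 163–186.

[Wa66] C. T. C. Wall, *Classification problems in differential topology, V. On certain 6-manifolds*, Invent. Math. 1 (1966).

[Ze63] E. C. Zeeman, *Seminar on combinatorial topology*, IHES, 1963–1966.
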